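# The maximal Thurston–Bennequin number of Montesinos and arborescent links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the maximal Thurston–Bennequin number of every Montesinos link, and an explicit finite recursion for that of every arborescent link. This also determines their arc indices. We prove as well that the maximal Thurston–Bennequin number of a knot and the arc index of a link are invariant under Conway mutation.

## 1. Introduction

Let $\overline{tb}(L)$ be the maximal Thurston–Bennequin number of an oriented link $L$ in the tight $S^3$. For a diagram $D$ of $L$ with writhe $w(D)$, put
$$c(D)=w(D)-\overline{tb}(L).$$
Thus $c(D)$ is the minimum of $-\mathrm{tw}$ over Legendrian representatives, where $\mathrm{tw}$ is the total twisting of the contact framing against the blackboard framing. It does not depend on orientations. By Dynnikov–Prasolov [DP, Cor. 3], the arc index is
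$$\alpha(L)=c(D)+c(D^*),\tag{1}$$
where $D^*$ is the mirror diagram.

### Previous results

Ng [N1] computed $\overline{tb}$ for two-bridge links by showing that the Kauffman bound is sharp. He later treated alternating links [N2], and Rutherford [Ru] characterized sharpness of the Kauffman bound by rulings. The strongest general formula I know is due to Kálmán [Ka]:
$$c(D)=\#\{\text{circles in the all-}A\text{ state of }D\}\quad\text{if $D$ is $A$-adequate.}\tag{2}$$
It gives the arc index of adequate links [VL].

For Montesinos links not covered by (2), the known results are partial. They concern:

- torus knots [EH1] and knots with few crossings [N3];
- many three-strand pretzel knots (see [N1, §1] and [LJ]), and other special families [JL, Le];
- bounds for almost alternating links [DL].

Both the Kauffman and the Khovanov bound fail to be sharp on Montesinos knots, for example on the mirrors of $10_{124}$ and $10_{132}$ [N2, N3]. Mutation invariance of the arc index is recorded as unknown in [JL], where it is checked for some families.

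### New results

A *tangle* is a diagram with four ends; closed components are allowed. We write $+$ for horizontal sum and $N$ for numerator closure. The tangles $[0]$ and $[\infty]$ consist of two horizontal and two vertical arcs respectively. The tangle $[1]$ is the crossing whose overstrand has negative slope, a right-handed half twist.

We write $[r]$ for a rational tangle of fraction $r$. For $r>0$ we use the alternating diagram built from $[1]$ by adding crossings on the right ($r\mapsto r+1$) and at the bottom ($r\mapsto r/(r+1)$). Let $\ell(r)$ be its number of crossings, and $v(r)$ the number added at the bottom. Montesinos links have diagrams
$$M(e;r_1,\dots,r_m)=N([r_1]+\dots+[r_m]+[e]),\qquad e\in\mathbb Z,\quad 0<r_j<1 .$$
Two-bridge links arise for $m\le2$.

Define *Farey intervals* recursively. The interval $[\frac01,\frac11]$ has level 1. An interval $[\frac pq,\frac{p'}{q'}]$ of level $s$ splits at $\frac{p+p'}{q+q'}$ into two intervals of level $s+1$. Let $S=S(r_1,\dots,r_m)$ be the largest level of a Farey interval for which, after some reordering of the $r_j$,
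$$\frac pq\le r_1<\frac{p+p'}{q+q'},\qquad \frac pq<1-r_2\le\frac{p'}{q'},\qquad r_j<\frac1{2q+q'-1}\quad(j\ge3).\tag{3}$$
Only finitely many intervals satisfy (3). Put $S=0$ if none does.

**Theorem A.** For $D=M(e;r_1,\dots,r_m)$ with $m\ge2$ and any orientation,
$$\overline{tb}=w(D)-\sum_j v(r_j)-\begin{cases}2,&e\ge0,\\ 1-S,&e=-1,\\ -e,&e\le-2.\end{cases}$$
For $m\ge3$,
$$\alpha=\sum_j\ell(r_j)+\begin{cases}e+2,&e\ge0,\\-S,&e=-1,\\0,&2-m\le e\le-2.\end{cases}$$
The remaining values of $e$ give mirror images of these links.

The new case is $e=-1$. The other cases also follow from (2).

**Theorem B.** The recursion of Section 6 computes $\overline{tb}$ and $\alpha$ for every arborescent link in finitely many explicit steps.

**Theorem C.** Mutant links have the same arc index. Mutant knots have the same $\overline{tb}$. So do oriented mutant links, if the orientations in the rotated tangle are all kept or all reversed.

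Theorems A and B come from an exact formula for sums of arbitrary tangles (Theorem 4.1). As a check, Theorem A recovers three values for which the Kauffman bound is not sharp [EH1, N3].

| Knot | Diagram | $w$ | $\sum v$ | $S$ | $\overline{tb}$ |
|---|---|---|---|---|---|
| $T(3,-4)$ | $M(-1;\frac12,\frac13,\frac13)$ | $-7$ | 5 | 1 | $-12$ |
| $T(3,-5)$ | $M(-1;\frac12,\frac13,\frac15)$ | $-9$ | 7 | 2 | $-15$ |
| mirror of $10_{132}$ | $M(-1;\frac12,\frac13,\frac27)$ | $5$ | 6 | 1 | $-1$ |

Convex Conway spheres were used for twist and double twist knots in [ENV, FV]. The idea of maximizing the twisting of an auxiliary circle comes from work on Seifert fibred spaces, such as [EH2]. The tuples in Theorem 4.1 have the same shape as those in the Jankins–Neumann–Naimi criterion for horizontal foliations [Na], which we do not use.

## 2. The profile of a tangle

Besides (1) and (2), we use the following standard facts.

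- *Convex surfaces* [Gi, Ho]. We use convex approximation, Giroux flexibility and Legendrian realization, also relative to a standard boundary collar. A Legendrian curve on a convex surface twists by $-\frac12$ against the surface for each intersection with the dividing set $\Gamma$. In a tight manifold, $\Gamma$ is connected on a sphere and has no closed component on a disc. On a disc with at least two dividing arcs, an outermost arc gives a bypass that destabilizes the Legendrian boundary.
- *Eliashberg* [El]. A convex germ with connected dividing set along $\partial B^3$ has a unique tight extension, up to isotopy relative to the boundary.
- *Bennequin* [Be]. In the tight $S^3$, $tb$ is bounded above on each link type, and $tb\le-1$ for unknots.

We fix the smooth link $L$ and vary the positive tight contact structure $\xi$ for which it is Legendrian. "After an isotopy" means after pulling $\xi$ back by an ambient isotopy preserving $L$. This does not change $\mathrm{tw}$.

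### Adapted surfaces

A surface $F$ transverse to $L$ is *adapted* if it has a transverse contact vector field that is tangent to $L$ near $F$. It then has an invariant neighbourhood $F\times\mathbb R$ meeting $L$ in vertical lines over points of $\Gamma$. Applying flexibility in this neighbourhood keeps the punctures $F\cap L$ on $\Gamma$.

**Lemma 2.1.** A sphere transverse to $L$ is adapted after an isotopy supported near it. The same holds for a disc, relative to a standard convex collar of its Legendrian boundary.

*Proof.* Near each puncture take coordinates in which $\xi=\ker(dz+x\,dy-y\,dx)$ and $L$ is the $x$-axis. Isotope $F$ to contain a small round sphere, minus a small disc about one of its two intersections with $L$. The characteristic leaf through the puncture now joins a source to a sink. This persists under a small perturbation making $F$ convex.

That leaf crosses $\Gamma$, so we may slide $\Gamma$ along the leaves until it contains the puncture. The Hamiltonian of a corresponding contact vector field vanishes at the puncture. Change it off $F$ so that it vanishes on $L$. The field is then tangent to $L$, and it is still transverse to $F$. ∎

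### Types of curves

View the boundary of a tangle ball as the pillowcase, with the four endpoints covered by $\mathbb Z^2$. Choose slopes so that $[r]$ is parallel to the two arcs of slope $r$.

A simple closed curve through all four endpoints consists of four arcs. Opposite arcs have equal slopes, and adjacent arcs have Farey-adjacent slopes. So isotopy classes of such curves correspond to edges of the Farey graph. We label these edges bijectively by $\mathbb Q$, and call the label the *type*.

- The edge $\{k,\infty\}$ has type $k\in\mathbb Z$. Put $I(k)=[k,\infty)$.
- An edge $\{a,b\}$ with finite $a<b$ has as its type the mediant $x$ of $a$ and $b$. Put $I(x)=[a,b)$.

The labelling commutes with negation and with integer translation. The equator has type $0$.

We need the following picture when $x$ has denominator $n\ge2$.

**(P)** The circle of slope $\infty$ cuts the sphere into two twice-punctured discs. The closed curve of slope $x$ meets each disc in $n$ parallel arcs separating the punctures. Pushing the outermost arcs onto the punctures gives the curve of type $x$.

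Indeed, in the plane this pushes a line of slope $x$ alternately onto the lattice points of the two neighbouring parallel lattice lines. The two slopes of the resulting zigzag are the endpoints of $I(x)$.

### Profiles

Choose a curve $\Gamma_x$ of each type, tangent to the equator at the four endpoints. Take $\Gamma_0$ to be the equator, and $\Gamma_{-x}$ to be the left–right reflection of $\Gamma_x$.

A *realization* of $(T,x)$ is a tight structure on the ball for which $T$ is Legendrian and the boundary is adapted with dividing set $\Gamma_x$. At the endpoints, the tangent line of $\Gamma_x$ represents both the contact and the blackboard framing. So the total twisting $\mathrm{tw}\in\frac12\mathbb Z$ is defined. Realizations exist by Legendrian approximation.

**Lemma 2.2.** A realization can be changed in a collar, without changing $\mathrm{tw}$, to have any prescribed invariant boundary germ with dividing set $\Gamma_x$. Consequently:

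1. a realization inside a tight manifold can be replaced by any realization of any tangle with the same type, preserving tightness;
2. realizations of $(T_1,x)$ and $(T_2,-x)$ glue to a Legendrian $N(T_1+T_2)$ in the tight $S^3$.

*Proof.* Attach an invariant end to the ball. After matching coorientations, two invariant structures with the same dividing set $\Gamma$ are joined by a path of such structures [Gi]. Along $\Gamma\times\mathbb R$ the vertical direction is Legendrian throughout the path, so Gray's vector field is vertical there. The Gray isotopy therefore preserves $\Gamma\times\mathbb R$, the strands and their twisting. Cut it off within the end. The two consequences follow from Eliashberg's theorem. ∎

By (2) of this lemma and Bennequin's bound, the twisting of realizations has a maximum $t(T,x)$. We call a realization attaining it *optimal*. Define the **profile** $h_T$ of $T$, and a universal function $\kappa$, by
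$$h_T(x)=t([\infty],x)-t(T,x),\qquad \kappa(x)=-t([\infty],x)-t([\infty],-x).$$
Another choice of $\Gamma_x$ changes $t(T,x)$ by a constant independent of $T$, so it does not change $h_T$.

Among Legendrian representatives of $N(T_1+T_2)$ whose separating sphere is adapted of type $x$, the least value of $-\mathrm{tw}$ is
$$F(x)=h_{T_1}(x)+h_{T_2}(-x)+\kappa(x).$$
Lemma 2.1 therefore gives
$$c(N(T_1+T_2))=\min_{x\in\mathbb Q}\big(h_{T_1}(x)+h_{T_2}(-x)+\kappa(x)\big).\tag{4}$$

Let $\rho$ be the counterclockwise quarter turn of the plane. It acts on slopes by $s\mapsto-1/s$, and hence on Farey edges and their types. Let $\mu$ be any of the three mutation involutions. These fix every slope. Then
$$h_{T+[1]}(x+1)=h_{[1]+T}(x+1)=h_T(x)-1,\qquad h_{\rho T}(\rho x)=h_T(x)-h_{[0]}(x),\qquad h_{\mu T}=h_T.\tag{5}$$

To see this, note that each operation $g$ is induced by an orientation-preserving diffeomorphism of the ball, which changes framings by an amount independent of $T$. So $h_{gT}(gx)-h_T(x)$ is independent of $T$. Evaluate it at $T=[\infty]$, or at $T=[0]$ for $\rho$. The tangle $[\infty]+[1]$ is $[\infty]$ with a negative curl, so its profile is $-1$.

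Also, $\rho$ preserves the equator and the blackboard framing. Hence $h_{\rho T}(0)=h_T(0)$.

**Proof of Theorem C.** A mutant pair has diagrams $N(T_1+T_2)$ and $N(\mu T_1+T_2)$. By (4) and (5) they have the same $c$, and so do their mirrors. By (1) they have the same arc index. Under the stated orientation condition, which can always be arranged for knots, their writhes agree too. ∎

## 3. Profiles on the Farey graph

Let $I(y)=[a,b)$, and let $u$ be the mediant of $a$ and $b$, where $\infty=1/0$. The *children* $y^L,y^R$ of $y$ are defined by $I(y^L)=[a,u)$ and $I(y^R)=[u,b)$. For example, $k^L=k+\frac12$ and $k^R=k+1$. This makes $\mathbb Q$ a tree, and each Farey triangle has sides $y,y^L,y^R$ for a unique $y$.

The *test interval* of the step $y\to y^L$ is $I(y^L)$. That of the step $y\to y^R$ is $I(y)$. Along a descending path, test intervals are nested.

**Lemma 3.1.** For every tangle $T$, the profile is integer valued and
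$$h_T(y)\ge h_T(y^L)\ge h_T(y^R)\ge h_T(y)-1.\tag{6}$$
For $r\in\mathbb Q$, the profile $h_{[r]}$ drops along a step exactly when $r$ lies in its test interval. Moreover $h_{[r]}(0)=v(r)$ for $r>0$, and $\kappa(0)=2$.

*Proof.* The coorientation of $\xi$ orients the equator. Hence, in a realization of type 0, each of the two open strands has twisting in $\frac12+\mathbb Z$. So $h_T(0)\in\mathbb Z$.

Near an arc of $\Gamma_0$ we may take the invariant collar to be $\ker(dz-y\,dt)$ with $\Gamma_0=\{y=0\}$. We can then draw fronts of small slope in $\Gamma_0\times\mathbb R$. Two arcs with one cusp each show that $t([\infty],0)\ge-1$, so $\kappa(0)\le2$. A front crossing between adjacent strands adds $[1]$ without changing $\mathrm{tw}$. Thus
$$\delta_T:=h_T(0)-h_{T+[1]}(0)=h_T(0)-h_T(-1)+1$$
is a nonnegative integer.

We have $\delta_{[\infty]}=1$. Since $[1]=\rho[-1]$, we have $\delta_{[-1]}+\delta_{[0]}=0$, so both terms vanish. In particular $h_{[1]}(0)=0$.

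A *corner* is a Farey triangle with a chosen vertex. Twisting and $\rho$ generate $PSL_2(\mathbb Z)$, so some composite $g$ takes a given corner $C$ to the corner $\infty$ of the triangle $(-1,0,\infty)$. Put $\delta_T(C)=\delta_{gT}\ge0$. By (5), the values at the corners $a,u,b$ of the triangle above are, up to constants independent of $T$,
$$h_T(y)-h_T(y^L),\qquad h_T(y^L)-h_T(y^R),\qquad h_T(y^R)-h_T(y).\tag{7}$$
Their sum is therefore independent of $T$. If $T$ is the rational tangle of one of the vertices, the value is 1 at that vertex and 0 at the other two. So for every $T$, exactly one corner of each triangle has $\delta_T(C)=1$, and the others have 0.

It follows that adding a crossing on the right does not increase $h_T(0)$. Adding one at the bottom increases it by $\delta_{\rho T+[-1]}\le1$. So $h_{[r]}(0)\le v(r)$ for $r>0$.

On the other hand, the all-$A$ state of $N([r])$ smooths every crossing horizontally. It has $v(r)+2$ circles, and each crossing joins two different circles. By (2) and (4),
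$$v(r)+2=c(N([r]+[0]))\le h_{[r]}(0)+\kappa(0)\le v(r)+2 .$$
Hence $\kappa(0)=2$ and $h_{[r]}(0)=v(r)$. In particular each bottom crossing does increase $h(0)$, which says that $\delta_{[s]}=1$ for all $s=-1/r-1<-1$.

Transporting this by $PSL_2(\mathbb Z)$, the corner with $\delta_{[r]}=1$ is $a$ if $r\in[a,u)$, is $u$ if $r\in[u,b)$, and is $b$ otherwise. Since $h_{[\infty]}=0$, the constants to be added to (7) are $0,0,1$. All the assertions follow. ∎

Define the *depth* by $\operatorname{dp}(k)=\operatorname{dp}(k+\frac12)=0$ for $k\in\mathbb Z$, increasing by one from a non-integer to each of its children. It is invariant under negation and integer translation. If $x$ has denominator $n\ge2$, then $\operatorname{dp}(x)\le n-2=\operatorname{dp}(1/n)$.

**Lemma 3.2.** $\kappa(x)=2+\operatorname{dp}(x)$.

*Proof.* Let $x,x'$ be the two sides at a corner $C$, ordered as in (7). We claim that
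$$F(x)-F(x')=\delta_{T_1}(C)-\delta_{T_2}(-C).$$
Twisting or rotating the two tangles in opposite senses does not change the framed link with its separating sphere. So it suffices to treat the corner $\infty$ of $(-1,0,\infty)$. There
$$F(0)=h_{T_1}(0)+h_{T_2}(0)+2,\qquad F(-1)=h_{T_1+[1]}(0)+h_{[-1]+T_2}(0)+2,$$
which proves the claim. Taking $T_1=T_2=[\infty]$ gives
$$\kappa(x)-\kappa(x')=\delta_{[\infty]}(C)-\delta_{[\infty]}(-C).\tag{8}$$
In a triangle with vertex $\infty$, the right side vanishes. In any other triangle it is $-1,0,1$ at the corners $a,u,b$. Since $\kappa(0)=2$, the lemma follows. ∎

We record three consequences. First, Lemma 3.1 gives
$$h_{[0]}(1/n)=-\max(n-1,1).\tag{9}$$
Next, by (6), the function $h_T+\kappa$ does not decrease from a non-integer to its children, and $h_T(k)\ge h_T(k+\frac12)\ge h_T(k+1)$. So (4) gives
$$c(N(T+[\infty]))=\min(h_T+\kappa)=2+h_T(k)\quad\text{for all large integers }k.\tag{10}$$
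Finally, let $x\notin\mathbb Z$ and $r\in I(x)$. Then $h_{[r]}$ drops at every step from $\lfloor r\rfloor+\frac12$ down to $x$. Its value at $\lfloor r\rfloor+\frac12$ equals its value at large integers. Hence
$$c(N([r]+[\infty]))=h_{[r]}(x)+\kappa(x).\tag{11}$$

## 4. Sums of tangles

Call $\mathbf x=(x_1,\dots,x_m)$ *admissible* if it is obtained from
$$(x,\,-x,\,1/n,\,\dots,\,1/n),$$
where $n\ge1$ is the denominator of $x$, by permuting the entries and adding integers of total sum zero. Its *weight* is
$$\omega(\mathbf x)=\kappa(x)+(m-2)\max(n-1,1).$$

**Theorem 4.1.** For $m\ge2$ and arbitrary tangles,
$$c(N(T_1+\dots+T_m))=\min_{\mathbf x\text{ admissible}}\Big(\sum_jh_{T_j}(x_j)+\omega(\mathbf x)\Big).$$

For $m=2$ this is (4). For $m\ge3$ it follows at once from the next two propositions. Let $L=N(T_1+\dots+T_m)$, with disjoint tangle balls $B_j$.

**Proposition 4.2.** Suppose $L$ is Legendrian. After an isotopy, all the spheres $\partial B_j$ are adapted and their types form an admissible tuple. The isotopy can be chosen to fix a given smaller concentric tangle ball $B^\circ\subset\operatorname{int}B_m$.

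**Proposition 4.3.** Let $\mathbf x$ be admissible. Among Legendrian representatives with each $\partial B_j$ adapted of type $x_j$, the least value of $-\mathrm{tw}$ is $\sum h_{T_j}(x_j)+\omega(\mathbf x)$.

### Proof of Proposition 4.2

There is an unknot $A$ bounding discs $P_1,\dots,P_m=P_0$, the *pages*, each meeting $L$ twice, such that $B_j$ lies in the sector between $P_{j-1}$ and $P_j$. The projection sphere meets each page in a *standard diameter* through its two punctures. All isotopies below are supported away from $B^\circ$.

**Step 1: the pages.** Make $A$ Legendrian by an isotopy, with $tb(A)=-n$ as large as possible. Then $n\ge1$. Choose a neighbourhood $D^2\times\mathbb R/2n\mathbb Z$ of $A$ with
$$\xi=\ker(\sin\pi z\,dX+\cos\pi z\,dY),$$
in which $P_j$ is the half-plane at polar angle $\pi\phi_j$. Here $\phi_0<\dots<\phi_m=\phi_0+2$.

On $P_j$ use the coordinate $\zeta=z+\phi_j$. Near $A$, the page has lines of singularities at $\zeta\in\mathbb Z$ and dividing arcs at $\zeta\in\frac12+\mathbb Z$. Make the pages adapted relative to these collars. Each has $n$ dividing arcs.

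Suppose $n\ge2$. An outermost arc without a puncture would give a bypass disjoint from $L$, contradicting the maximality of $tb(A)$. There are only two punctures. So the $n$ arcs are parallel, with one puncture on each outermost arc. The two outermost half-discs are centred at $\zeta=c_j$ and $\zeta=c_j+n$, for some integer $c_j$ defined modulo $n$.

**Step 2: rounding.** Let $\gamma$ be a plane curve with tangent angle $\psi$. The surface $\gamma\times\mathbb R/2n\mathbb Z$ is convex. Indeed, the model covers the space of contact elements of the plane, so a normal field to $\gamma$ lifts to a contact field. The surface is singular where $\psi/\pi+z\in\mathbb Z$, and its dividing set is $\psi/\pi+z\in\frac12+\mathbb Z$.

Round the corner of $P_{j-1}\cup P_j$ inside its sector in this way. The tangent angle changes by $\pi(\phi_j-\phi_{j-1}-1)$. Hence:

**(R)** A singular line or dividing arc at $\zeta$ on $P_{j-1}$ continues to the one at $\zeta+1$ on $P_j$.

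Push the rounded spheres slightly into their sectors along their contact fields. They become disjoint adapted spheres, which we may take to be the $\partial B_j$.

**Step 3: the types.** For $n\ge2$, take the arc in $P_j$ from $c_j$ to $c_j+n$ that crosses each dividing arc once and passes through both punctures. For $n=1$, take the dividing arc itself, starting at $\zeta=c_j+\frac12$.

The mapping class group of a twice-punctured disc is generated by the half twist. So this arc is obtained from the standard diameter, whose ends we place at $z=0,n$, by rotating the boundary through a well-defined real amount. Choose $c_j\in\mathbb Z$ so that this amount is $c_j-\phi_j$, plus $\frac12$ if $n=1$. Then $c_m=c_0+2$. Put
$$a_j=c_{j-1}+1-c_j,\qquad\text{so that}\qquad\sum_j a_j=m-2 .$$

By (R), the dividing set on $\partial B_j$ consists of two standard disc patterns, joined across an annulus with displacement $a_j$ in $z$. A displacement of $n$ is a half twist. It is right-handed, because $A$ links its oriented meridian positively.

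Since the dividing set is connected, $\gcd(a_j,n)=1$. By (P), or directly when $n=1$, its type is
$$x_j=a_j/n.$$
If $n=1$, this tuple is admissible. For $n\ge2$ we need the following obstruction.

**Lemma 4.4.** Suppose three pages in the tight $S^3$ each have $n\ge2$ parallel dividing arcs. Then one of the three associated numbers $a_1,a_2,a_3$ is congruent to 1 modulo $n$.

*Proof.* The link $L$ plays no role here. Suppose the conclusion fails, and take representatives $2\le a_j\le n-1$. They are prime to $n$, and their sum is $n+1$ or $2n+1$. We construct a Legendrian unknot $K$ with $tb(K)\ge0$.

Extend the pages and the $a_j$ periodically, with $\phi_{j+3}=\phi_j+2$. Choose the centres so that $c_j=c_{j-1}+1-a_j$.

For $0<|k|<n$, the *chord of radius $k$* in $P_j$ runs from $\zeta=c_j+k$ to $\zeta=c_j-k$ within one strip of $P_j\setminus\Gamma$. Realize it as a Legendrian arc that follows the singular lines near $A$. By (R), chords of radii $k_{j-1}$ and $k_j$ in consecutive pages are joined by a singular line of the rounded corner whenever
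$$k_{j-1}+k_j=a_j .\tag{12}$$
Call that connecting line a *junction*.

A closed curve $K$ made in this way carries a ribbon, cut from the pages and the rounded corners. The number $tb(K)$ is the ribbon framing minus half the number of intersections of $K$ with dividing arcs.

The isotopy class of the ribbon is unchanged if we rotate the pages while keeping their $\zeta$-coordinates. So we may compute it with $\phi_j-\phi_{j-1}=\frac23$. Then the height $z$ decreases by $2k_j-\frac13$ from the middle of the junction before the $j$th chord to the middle of the junction after it.

Call $K$ *monotone* if all these decreases are positive and their sum is $2n$. In that case, pushing the chords towards $A$ isotopes $K$ to $A$. At each junction the ribbon plane turns by $-\pi/3$, while $z$ runs once around $A$ in the negative direction. Therefore:

*A monotone curve with $J$ junctions is an unknot with ribbon framing $+J/6$.*

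*Case 1: $a_1+a_2+a_3=2n+1$.* Use the chord of radius $n-a_3$ in $P_1$ and the chord of radius $n+1-a_1$ in $P_2$. In $P_3$ use a Legendrian arc from $c_3+(n-a_2)$ to $c_3-(n+1-a_2)$ that crosses one dividing arc.

All four radii lie in $[1,n-1]$, and the three matching conditions (12) hold. The curve is monotone. So $tb(K)=\frac36-\frac12=0$.

*Case 2: $a_1+a_2+a_3=n+1$.* Relabel cyclically so that $a_3$ is the largest. Use six chords, with
$$(k_1,\dots,k_6)=(1,\ \ a_2-1,\ \ a_3-a_2+1,\ \ n-2a_3,\ \ a_3-a_1+1,\ \ a_1-1).$$
They satisfy (12) cyclically, and $\sum(2k_j-\frac13)=2n$. All radii except possibly $k_4$ are positive. Also $k_4\ne0$, since $a_3\ge2$ is prime to $n$.

Chords $j$ and $j+3$ lie in the same page, about opposite centres. They are disjoint, because the three sums $|k_j|+|k_{j+3}|$ are
$$1+|n-2a_3|,\qquad n+1-2a_1,\qquad n+1-2a_2,$$
and each is less than $n$. So $K$ is embedded. If $k_4>0$, it is monotone and $tb(K)=1$.

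Suppose $k_4<0$. Since $k_3+k_4=a_1$ and $k_4+k_5=a_2$ are at least 2, the order of the junctions along $A$ differs from the monotone order only by exchanging the two ends of the fourth chord. Shrink that chord to a small arch in $P_4$.

Across a forward arch, the ribbon plane turns by $-2\pi/3$. In a direct passage from $P_3$ to $P_5$, it turns by $+\pi/3$. So a forward arch is a direct passage with one positive half twist. The backward arch is its reflection in a plane $z=\text{const}$, and so has one negative half twist. Thus $K$ is again an unknot, and $tb(K)=1-1=0$.

Each case contradicts Bennequin's inequality. ∎

**Step 4: conclusion.** Put $b_j=a_j-1$, so that $\sum b_j=-2$. Apply Lemma 4.4 to any three of the pages. It says that whenever the cyclic sequence $(b_j)$ is divided into three consecutive blocks, some block has sum $0$ modulo $n$.

If $n=2$, all $b_j$ vanish modulo $n$. Let $n\ge3$. Discard the terms that vanish modulo $n$, and suppose that $b_1,\dots,b_s$ remain, with $s\ge3$.

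The blocks $(b_1)$, $(b_2)$, $(b_3,\dots,b_s)$ give $b_3+\dots+b_s\equiv0$. Hence $s\ge4$ and $b_1+b_2\equiv-2\not\equiv0$. The blocks $(b_1,b_2)$, $(b_3)$, $(b_4,\dots,b_s)$ then give $b_4+\dots+b_s\equiv0$. So $b_3\equiv0$, a contradiction.

Thus $a_j\equiv1\pmod n$ with at most two exceptions. Since $\sum a_j=m-2$, the tuple $(a_j/n)$ is admissible. ∎

### Proof of Proposition 4.3

By Lemma 2.2, the least value has the form $\sum h_{T_j}(x_j)+W(\mathbf x)$, where $W$ does not depend on the tangles. We put $W=\infty$ if there is no such representative.

Moving half twists between adjacent balls and using (5) shows that $W$ is unchanged when integers of sum zero are added to the entries. So assume that $\mathbf x$ is a permutation of $(x,-x,1/n,\dots,1/n)$.

*Lower bound.* Put $[0]$ in the balls of type $1/n$, and $[\infty]$ in the ball of type $-x$. In the ball of type $x$ put $[r]$ with $r\in I(x)$, or $[\infty]$ if $x$ is an integer. Since $-\mathrm{tw}\ge c$, equations (9)–(11) give $W\ge\omega$.

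*Upper bound.* Take any tangles $T,T'$, and glue optimal realizations of $(T,x)$ and $(T',-x)$. Let $A$ be a circle of slope $\infty$ on the separating sphere, meeting $\Gamma_x$ in $2n$ points. By Lemma 2.2, we may choose the germ near $A$ to be the model of Step 1. The two hemispheres are then pages with the dividing patterns considered above.

Insert $m-2$ further pages, each a $C^\infty$-small push-off of one of these two. Use a half-plane at a nearby angle close to $A$, and a translate in the invariant neighbourhood away from $A$. Each new page is adapted and has the same $c_j$ as its neighbour.

By Step 3, each thin sector has type $1/n$, and it contains $[0]$. The other two sectors keep their types $x$ and $-x$. Any cyclic order of the entries can be obtained in this way. Therefore
$$h_T(x)+h_{T'}(-x)+(m-2)h_{[0]}(1/n)+W\le h_T(x)+h_{T'}(-x)+\kappa(x).$$
By (9), $W\le\omega$. ∎

## 5. Proof of Theorem A

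For $r,u\in(0,1)$, let $\sigma_r(u)$ be the number of steps from $\frac12$ down to $u$ whose test interval contains $r$. Thus $\sigma_r(u)\le\operatorname{dp}(u)$. For $k\in\mathbb Z$, Lemma 3.1 gives
$$h_{[r]}(k)=v(r)-\min(k,1),\qquad h_{[r]}(k+u)=v(r)-1+\begin{cases}0,&k>0,\\-\sigma_r(u),&k=0,\\1-k,&k<0.\end{cases}$$

Absorb $[e]$ into the last tangle, and apply Theorem 4.1 and (5). Then $c(D)-\sum v(r_j)$ is the minimum of
$$G=-e+\omega+\sum_j\big(h_{[r_j]}(x_j)-v(r_j)\big)$$
over tuples such that $(x_1,\dots,x_{m-1},x_m+e)$ is admissible, where $\omega$ is its weight.

**Tuples with $n=1$.** Here $\omega=m$, and the $x_j$ are arbitrary integers with sum $m-2-e$. The least value of $G$ is
$$m-e-\min(m,\,m-2-e)=\max(2,-e).$$

**Tuples with $n\ge2$.** Write $x_j=k_j+u_j$, where $(u_j)$ is a permutation of $(u,1-u,1/n,\dots,1/n)$ with $0<u<1$. Then $\sum k_j=-e-1$. With $E=\operatorname{dp}(u)+(m-2)(n-2)$, we get
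$$G=-e+E-\sum_{k_j=0}\sigma_{r_j}(u_j)+\sum_{k_j<0}(1-k_j).$$

We have $\sum_j\operatorname{dp}(u_j)=E+\operatorname{dp}(u)$, and each $\operatorname{dp}(u_j)$ is at least $\operatorname{dp}(u)$. So if some $k_j$ is nonzero, the first sum in $G$ is at most $E$, and $G\ge-e$. If in addition $e\ge-1$, then some $k_j$ is negative and the last sum is at least $e+2$. Such tuples therefore satisfy $G\ge\max(2,-e)$. This proves the formula for $e\ne-1$.

Let $e=-1$. It remains to consider tuples with all $k_j=0$. After reordering, $G=1-Q$, where
$$Q=\sigma_{r_1}(u)+\sigma_{r_2}(1-u)-\operatorname{dp}(u)-\sum_{j\ge3}\#\{i:\ 2\le i\le n-1,\ r_j\ge1/i\}.$$
For $n=2$ we have $Q=0$. We must show that $\max Q=S$.

Choose a maximizer with $n$ least, and suppose $n\ge3$. Replacing $u$ by its parent lowers $n$, so it must strictly lower $Q$. The first three terms together drop by at most one. They drop only if the last steps to $u$ and to $1-u$ are both counted. The subtracted sum does not increase, and it decreases unless $r_j<1/(n-1)$ for all $j\ge3$.

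So both last steps are counted, and the subtracted sum is zero. Since test intervals are nested, every step is counted, and $Q=\operatorname{dp}(u)$.

One of $u$ and $1-u$ is a left child. Exchanging the first two indices if necessary, write $u=y^L$ with $I(y)=[\frac pq,\frac{p'}{q'})$. Then $1-u=(1-y)^R$ and $n=2q+q'$, and $\operatorname{dp}(u)$ is the level of $[\frac pq,\frac{p'}{q'}]$. The conditions just found are exactly (3). Conversely, any interval satisfying (3) gives a tuple for which $Q$ is its level. Thus $\max Q=S$, which proves the formula for $\overline{tb}$.

**The arc index.** Rotating the mirror of $[r]$ by a quarter turn gives $[1/r]$, up to mutation. So the profile of the mirror has the value $v(1/r)=\ell(r)-1-v(r)$ at 0.

By Lemma 3.1, this profile differs by a constant from that of $[1-r]+[-1]$, whose value at 0 is $v(1-r)$. Comparing $D^*$ with $M(-e-m;1-r_1,\dots,1-r_m)$ in Theorem 4.1, we obtain
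$$c(D^*)=\sum_j\big(\ell(r_j)-1-v(r_j)\big)+e+m\qquad\text{for }e\ge2-m.$$
Add $c(D)$ and use (1). ∎

The next corollary extends the results of Lee and Jin [LJ], which concern three-strand pretzel knots with $q_1\le4$.

**Corollary 5.1.** Let $p\ge2$, $k\ge2$ and $2\le q_1\le\dots\le q_k$. The pretzel link $P(-p,q_1,\dots,q_k)$ has arc index $p+\sum q_i-S$, where
$$S=\begin{cases}p+1,&q_1=p+1\text{ and }q_2>3p,\\ p,&q_1=p+1\text{ and }2p<q_2\le3p,\\ \min(p,\,q_1-2),&\text{otherwise.}\end{cases}$$

*Proof.* The link is $M(-1;1-\frac1p,\frac1{q_1},\dots,\frac1{q_k})$. In (3), the entry $1-\frac1p$ must be $r_1$ or $r_2$. Let $1/q$ be the other of these two.

If $r_2=1-\frac1p$, there are two possibilities:

- $[0,\frac1s]$, of level $s$, with $s\le\min(p,q_1-2)$;
- $[\frac1{p+1},\frac1p]$, of level $p+1$, with $q=p+1$ and all other $q_i>3p+1$.

If $r_1=1-\frac1p$, there are also two:

- $[\frac{p-1}p,1]$, of level $p$, with $q>p$ and all other $q_i>2p$;
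- $[\frac{p-1}p,\frac p{p+1}]$, of level $p+1$, with $q=p+1$ and all other $q_i>3p$.

Take the largest level that occurs. ∎

## 6. Arborescent links

An arborescent link is the closure of a tangle built from rational tangles by sums and rotations. Equation (5) handles rotations. Equation (10) handles closures, since $N(T)=N(\rho T+[\infty])$. It remains to handle sums.

Define
$$d(y,x)=\max_T\big(h_T(x)-h_T(y)\big).$$
Give the arrows $y\to y^L$ and $y^L\to y^R$ cost 0, and the arrow $y^R\to y$ cost 1. Then $d(y,x)$ is the least cost of a directed path from $y$ to $x$.

Explicitly, let $z$ be the nearest common ancestor of $y$ and $x$. The least cost is the number of steps from $y$ up to $z$, reduced by one if $y$ is on the left branch at $z$ and $x$ is on the right branch. By (6) this bounds $d(y,x)$ from above. By Lemma 3.1 it is attained by $[r]$ with $r\in I(y)$, or by $[\infty]$ if $y=z$.

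Negation reverses arrows. Summing (8) along paths gives
$$d(-x,-y)=d(y,x)+\kappa(x)-\kappa(y).\tag{13}$$

**Theorem 6.1.** For arbitrary tangles,
$$h_{T_1+T_2}(x)=\min_{\mathbf x}\Big(h_{T_1}(x_1)+h_{T_2}(x_2)+\omega(\mathbf x)-\kappa(x_3)+d(-x_3,x)\Big),\tag{14}$$
where $\mathbf x=(x_1,x_2,x_3)$ ranges over admissible triples.

*Proof.* Apply Proposition 4.3 with $T_3=[\infty]$, and regard the complement of $B_3$ as a realization of $T_1+T_2$. This gives
$$h_{T_1+T_2}(-x_3)+\kappa(x_3)\le h_{T_1}(x_1)+h_{T_2}(x_2)+\omega(\mathbf x).$$
By the definition of $d$, the inequality $\le$ in (14) follows.

Conversely, take an optimal realization of $(T_1+T_2,x)$ on a ball $B$. Cap it off with a realization of $([\infty],-x)$ on a ball $B^\circ$. Apply Proposition 4.2 relative to $B^\circ$, obtaining an admissible triple $\mathbf x$.

The ball $B'=S^3\setminus\operatorname{int}B_3$ lies in $B$, and $B\setminus B'$ is a collar. Put $\lambda=t([\infty],-x_3)-\mathrm{tw}(B')$.

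Replace $B'$ by an optimal realization of an arbitrary tangle $T$. This shows that
$$h_T(x)\le h_{T_1+T_2}(x)-\lambda+h_T(-x_3).$$
Hence $h_{T_1+T_2}(x)\ge\lambda+d(-x_3,x)$.

Now instead replace $B_3$ by an optimal realization of $[\infty]$. Proposition 4.3 gives
$$\lambda+\kappa(x_3)\ge h_{T_1}(x_1)+h_{T_2}(x_2)+\omega(\mathbf x).$$
Together these prove the inequality $\ge$. ∎

### Proof of Theorem B

We show that the profiles in the recursion are described by finite data. Call a profile *rational* if it is $h_{[r]}$ plus a constant, where $r\in\mathbb Q\cup\{\infty\}$. Call it *finite* if it has the form
$$h(x)=\min_{y\in Y}\big(g(y)+d(y,x)\big)$$
for a finite set $Y$ and a function $g:Y\to\mathbb Z$.

Both classes are preserved, explicitly, by twisting and rotation. This follows from (5), which gives
$$d(y+1,x+1)=d(y,x),\qquad d(\rho y,\rho x)=d(y,x)-h_{[0]}(x)+h_{[0]}(y).$$
In both classes, the eventual value in (10) can be read off. So it suffices to show that (14) takes two profiles $h_1,h_2$ from these classes to a computable profile in one of them.

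*Degenerate summands.* If one profile is rational with integer fraction, use (5).

Suppose one has fraction $\infty$; up to a constant, say $h_2=0$. Every admissible triple satisfies $\omega-\kappa(x_3)\ge\kappa(x_1)-1$. So (14) is at least $\min(h_1+\kappa)-1$. Integer triples with $x_1$ and $x_3$ large attain this value. Hence the sum has a constant profile, computed by (10).

*All other summands.* Call $y$ *inactive* for $h$ if $h$ has the same value at $y$ and at both its children. We can compute an integer $R\ge3$ with the following properties.

- **(a)** Each $h_i$ is constant on $x\ge R$, and $h_i(x)+\lfloor x\rfloor$ is constant on $x\le-R$.
- **(b)** For $k\in\mathbb Z$ and $n\ge R$, the vertex $k+1/n$ is inactive for both profiles.
- **(c)** If $y$ has denominator at least $R$ and $k\in\mathbb Z$, then $y$ is inactive for $h_1$ or $k-y$ is inactive for $h_2$.

For a finite profile, these follow from the explicit formula for $d$. Only ancestors of $Y$ can be active, and only finitely many of those are non-integers.

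For $h_{[r]}$, the vertex $y$ is active exactly when $r\in I(y)$. This gives (a), and also (b) because $r\notin\mathbb Z$.

For (c) with two rational profiles, take $R$ larger than the sum of the denominators of $r_1$ and $r_2$. If both vertices were active, then $r_1$ and $k-r_2$ would be the left and right endpoints of $I(y)$. The denominator of $y$ would then equal that sum, a contradiction.

We claim that, for every $x$, the minimum in (14) is attained on the finite set of triples with
$$n<2R,\qquad |x_1|<R+1,\qquad |x_2|<R+1.\tag{15}$$

Fix $x$ and put $H(z)=d(-z,x)-\kappa(z)$. By (13), $H(z')-H(z)\le d(z,z')$. So $H$ satisfies (6). We are minimizing
$$\Phi=h_1(x_1)+h_2(x_2)+H(x_3)+\omega.$$
There are three moves that do not increase $\Phi$.

1. Let $n\ge3$. Replace the two paired entries by their parents, whose denominator $n'$ satisfies $n/2\le n'<n$. Replace the remaining entry $k+1/n$ by $k+1/n'$. This lowers $\omega$ by $1+n-n'$. It takes $2+n-n'$ upward steps, each costing at most one. So $\Phi$ does not increase if one of these steps ends at an inactive vertex. This happens if $n\ge2R$, by (b) or (c). It also happens if $|x_i|\ge R+1$ for some $i\in\{1,2\}$, by (a).

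2. Let $n=2$ and $|x_i|\ge R+1$ for some $i\in\{1,2\}$. Subtract $\frac12$ from $x_i$, and add $\frac12$ to the other two entries. The new triple is admissible and has the same weight 3. By (a) and (6), $\Phi$ does not increase.

3. Let $n=1$ and $|x_i|\ge R+1$ for some $i\in\{1,2\}$. Move $x_i$ one unit towards 0, and move $x_3$ one unit in the opposite direction. Again (a) and (6) show that $\Phi$ does not increase.

Repeating these moves leads into the set (15). So (14), restricted to (15), presents $h_{T_1+T_2}$ as a finite profile.

By induction we compute the profile of every arborescent tangle. Equation (10) then gives $c$, and hence $\overline{tb}$, for its closure. Applying the same procedure to the mirror gives $\alpha$ by (1). ∎
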